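\documentclass[10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\def\Oscr{\mathcal{O}}
\def\Uscr{\mathcal{U}}
\def\PP{\mathbb{P}}
\def\YY{\mathbf{Y}}
\def\ot{\otimes}
\def\tl{\triangleleft}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fs{\mathfrak{s}}
\def\fu{\mathfrak{u}}
\def\fz{\mathfrak{z}}
\def\fsl{\mathfrak{sl}}
\def\fgl{\mathfrak{gl}}
\DeclareMathOperator{\uaut}{\underline{aut}}
\DeclareMathOperator{\uend}{\underline{end}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
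\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}

\title[Yangians and non-commutative symmetries]{Yangians and the non-commutative symmetries of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manin's universal coacting Hopf algebra of a polynomial ring is a non-commutative version of $\Oscr(\GL_n)$. We determine the corresponding infinitesimal symmetries of other commutative spaces. For a Grassmannian, and more generally for an irreducible compact Hermitian symmetric space $G/P$, projective spaces excepted, we prove that the universal connected Hopf algebra acting on the structure sheaf is Drinfeld's Yangian $Y(\fg)$. We then compute this universal Hopf algebra for every smooth projective variety with reductive automorphism group. It is assembled from an enveloping algebra, Yangians, and non-commutative general linear groups. Finally we show that the Yangian acts on all $\Ext$-groups between exceptional objects in the derived category of $G/P$.
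\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To a connected graded algebra $A$ Manin \cite{manin} attaches a universal coacting Hopf algebra $\uaut(A)$. It need not be commutative when $A$ is, so an ordinary projective variety may have symmetries which no group detects. This is often called hidden symmetry.

The basic example is $A=k[x_1,\ldots,x_n]$, where $\uaut(A)$ is the non-commutative general linear group $\Oscr_{\tt nc}(\GL_n)$. Raedschelders and Van den Bergh \cite{rvdb1,rvdb2} showed that its comodules behave much like the representations of a reductive group. They proposed to study it with the methods of algebraic group theory, and did so for $n=2$.

Two questions remain. Which other varieties have hidden symmetry, and what replaces $\Oscr_{\tt nc}(\GL_n)$ for the other simple groups? In this paper we answer both at the infinitesimal level, for varieties with reductive automorphism group. The answer to the second question turns out to be the Yangian.

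We work over an algebraically closed field $k$ of characteristic zero. A Hopf algebra is \emph{connected} if its coradical is $k$. The cocommutative ones are the enveloping algebras, so connected Hopf algebras are the natural non-commutative analogue of Lie algebras. For a smooth projective variety $X$ there is a universal connected Hopf algebra $\Uscr(X)$ over which $\Oscr_X$ is a sheaf of module algebras (see \S\ref{sec:universal}). Its Lie algebra of primitive elements is $H^0(X,T_X)$. In the same way a graded commutative domain $A$ has a universal Hopf algebra $\Uscr(A)$. This is the algebra of distributions of Manin's Hopf algebra,
\[
\Uscr(A)=\Dist(\uaut(A)):=\textstyle\bigcup_n(\uaut(A)/I^n)^*,\qquad I=\ker\epsilon .
\]

By a \emph{Hermitian symmetric space} we mean a variety $X=G/P$, where $G$ is simple and $P$ is a proper parabolic subgroup with abelian unipotent radical. These are the Grassmannians, the quadrics of dimension at least three, the Lagrangian Grassmannians, the spinor varieties, and two varieties of types $E_6$ and $E_7$. The \emph{coordinate ring} of $X$ is $A=\bigoplus_n H^0(X,L^n)$, with $L$ the ample generator of the Picard group. Our first main result is the following.

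\begin{theorem}[Theorems \ref{th:yangian}, \ref{th:pointed}]
\label{th:A}
Let $X=G/P$ be a Hermitian symmetric space which is not a projective space, and let $A$ be its coordinate ring. There are isomorphisms of Hopf algebras
\[
\Uscr(X)\cong Y(\fg),\qquad \Dist(\uaut(A))\cong\YY(\fg).
\]
Here $Y(\fg)$ is the Yangian and $\YY(\fg)=Y(\fg)\ot k[e]$ has the coproduct \eqref{eq:twisted}.

If $X$ is not a quadric either, then every pointed Hopf algebra acting inner faithfully on the graded algebra $A$ is a Hopf subalgebra of $\YY(\fg)\rtimes k\Aut(A)$.
\end{theorem}

Thus the relations and the coproduct of the Yangian are determined by a universal property of a commutative variety. For instance, the classical Pl\"ucker relations for $\operatorname{Gr}(m,n)$, $2\le m\le n-2$, determine $Y(\fsl_n)$. Projective spaces are excluded because they have more symmetry: they satisfy fewer quadratic constraints (Lemma \ref{lem:K}), and one obtains $\Oscr_{\tt nc}(\GL_n)$.

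Our second result says that there is no other source of infinitesimal hidden symmetry. Let $X$ be a smooth projective variety such that $\Aut^0(X)$ is a reductive linear algebraic group. We call a simple factor of $\Aut^0(X)$ \emph{Hermitian} if its general orbit is a Hermitian symmetric space, or a finite cyclic quotient of the punctured cone over one.

\begin{theorem}[Theorem \ref{th:reductive}]
\label{th:B}
Write $H^0(X,T_X)=\fg_1\oplus\cdots\oplus\fg_r\oplus\fg'$ as a sum of ideals, where the $\fg_i$ are the Hermitian factors. Let $A_i$ be the coordinate rings of the corresponding symmetric spaces. Then
\[
\Uscr(X)\cong\bigl(\Uscr(A_1)\ot\cdots\ot\Uscr(A_r)\ot U(\fg')\bigr)\big/(e_1-z_1,\ldots,e_r-z_r),
\]
where $e_i$ is the Euler derivation of $A_i$ and $z_i$ is an explicit central element of $\fg'$. Each $\Uscr(A_i)$ is either $\YY(\fg_i)$ or of the form $\Dist(\Oscr_{\tt nc}(\GL_n))$. In particular $\Uscr(X)$ is cocommutative if and only if $r=0$.
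\end{theorem}

Exceptional objects in $D^b(X)$ are equivariant for any simply connected semisimple group acting on $X$ \cite{polishchuk}. Our third result extends this to the Yangian.

\begin{theorem}[Theorem \ref{th:ext}]
\label{th:C}
Let $X=G/P$ be a Hermitian symmetric space of dimension at least two. For all exceptional objects $E,F\in D^b(X)$ the spaces $\Ext^i(E,F)$ are canonically $Y(\fg)$-modules, and Yoneda products are $Y(\fg)$-linear.
\end{theorem}

These results concern connected and pointed Hopf algebras. We do not determine $\uaut(A)$ away from the identity. When $\Aut^0(X)$ is not reductive we obtain only an upper bound for $\Uscr(X)$ and a criterion for cocommutativity (Proposition \ref{prop:bound}).

We close with some related work. Etingof and Walton proved that semisimple Hopf algebras act on commutative domains only through groups \cite{ew1}, and studied finite dimensional pointed Hopf algebras acting on fields \cite{ew2}. Cocommutative quotients of Manin's Hopf algebras were recently studied in \cite{br}.

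The operators by which $Y(\fg)$ acts on $A$ are not new. Drinfeld \cite{drinfeld} found that the $\fg$-modules $H^0(X,L^n)$ extend to the Yangian, and we recover this along the way. For projective space, a link between Manin matrices and the Yangian was found by Chervov and Falqui \cite{cf}. The point of Theorem \ref{th:A} is the universal property.

Two further sources guided us, although the proofs use neither. One is the Yangian symmetry of sigma models with symmetric target, surveyed in \cite{mackay}. The other is the principle, due to Tamarkin, that the Koszul dual of an $E_2$-algebra is a Hopf algebra; Costello \cite{costello} used it to obtain the Yangian from gauge theory. Here the relevant $E_2$-algebra is the Hochschild complex of $X$. Finally, our action differs from the Yangian actions on the equivariant cohomology of quiver varieties \cite{mo}, in which $\fg$ does not act on the variety.

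\section{Preliminaries}

Varieties are irreducible. We use Sweedler's notation without summation signs. We regard $S^2V$ and $\Lambda^2V$ as subspaces of $V\ot V$, with $x\wedge y=x\ot y-y\ot x$.

\subsection{Connected coalgebras}
\label{sec:connected}

We use the following standard facts, for which see \cite{sweedler,montgomery-book,mm}. Let $C$ be a connected coalgebra, with coradical filtration $(C_n)_n$ and space of primitive elements $V$.

A coalgebra map out of $C$ is injective if it is injective on $V$. The iterated reduced coproducts give a natural embedding of $\gr C$ in the tensor coalgebra $T^c(V)$. A connected bialgebra is a Hopf algebra with bijective antipode, and in that case the embedding is multiplicative for the shuffle product. Thus $\gr C$ is commutative. If $\dim V<\infty$ it is a polynomial ring, being the graded dual of an enveloping algebra.

Let $V$ be finite dimensional and let $K\subset\Lambda^2V$ be a subspace. We write $\fm(K)$ for the graded Lie algebra generated by $V^*$ with the quadratic relations $K^\perp\subset\Lambda^2V^*$. The graded dual of $U(\fm(K))$ is
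\[
C(K)=\bigoplus_{n\ge0}\ \bigcap_{i+j=n-2}V^{\ot i}\ot(S^2V+K)\ot V^{\ot j}\ \subset\ T^c(V),
\]
where the summands for $n=0,1$ are $k$ and $V$.

\subsection{The exterior square of a simple Lie algebra}

Let $\fg$ be a simple Lie algebra with highest root $\theta$ and root vectors $e_\beta$. We identify $\fg$ with $\fg^*$ by the Killing form. Let $(x_a)_a$ be an orthonormal basis, and put
\[
\Omega=\textstyle\sum_a x_a\ot x_a,\qquad \delta(x)=[x\ot1,\Omega]\in\Lambda^2\fg .
\]
Then
\begin{equation}
\label{eq:delta}
(\delta(x),u\ot v)=(x,[v,u]).
\end{equation}
The composition of $\delta$ with the bracket is a non-zero scalar. Hence there is an orthogonal decomposition $\Lambda^2\fg=\delta(\fg)\oplus N$, where $N=N(\fg)$ is the kernel of the bracket. For $\fsl_2$ one has $N=0$.

\begin{proposition}[\cite{kostant,gl}]
\label{prop:gl}
Assume $\fg\ne\fsl_2$.
\begin{enumerate}
\item $N$ is the direct sum of the simple modules with highest weight vectors $e_\theta\wedge e_{\theta-\alpha}$, where $\alpha$ runs through the simple roots with $(\theta,\alpha)\ne0$. In particular $\Hom_\fg(N,\fg\oplus k)=0$.
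\item $\fm(\delta(\fg))=t\fg[t]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Garland--Lepowsky theorem \cite{gl}, $H_j(t\fg[t])$ is a sum of simple $\fg$-modules, one for each minimal coset representative $w$ of length $j$ in the affine Weyl group. The summand for $w$ is generated by the wedge of the root vectors of the inversions of $w$. For $j=2$ we have $w=s_0s_\alpha$ with $(\theta,\alpha)\ne0$. As $\fg\neq\fsl_2$ the inversions are $\alpha_0$ and $\alpha_0+\alpha$. So $H_2$ is concentrated in $t$-degree two, where it equals $N$. This gives (1), after applying the Chevalley involution. It also gives (2), since $t\fg[t]$ is generated in degree one.
\end{proof}

If $\fg=\fsl_n$ with $n\ge3$, the relevant $\alpha$ are the two end nodes of the Dynkin diagram. The two summands of $N$ are then non-isomorphic and dual to each other. In all other types $N$ is simple.

\subsection{Yangians}

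Assume $\fg\ne\fsl_2$. Let $\widetilde Y$ be the algebra generated by $U(\fg)$ and elements $J(x)$, linear in $x\in\fg$, subject only to $[x,J(y)]=J([x,y])$. It is a Hopf algebra in which $\fg$ is primitive and
\[
\Delta(J(x))=J(x)\ot1+1\ot J(x)+\tfrac12\delta(x).
\]
We filter it by \emph{$J$-degree}, giving $x$ degree $0$ and $J(x)$ degree $1$. The Yangian $Y=Y(\fg)$ is a quotient Hopf algebra of $\widetilde Y$. We need only the following two properties; see \cite{drinfeld}, \cite[\S12.1]{cp} and \cite[\S2.1]{grw}.
\begin{enumerate}
\item[(Y1)] The associated graded of $Y$ for the $J$-degree is $U(\fg[t])$, with $J(x)$ corresponding to $xt$. The map $\Delta-\Delta^{\rm op}$ lowers the $J$-degree, and induces the cobracket $xt^m\mapsto\delta(x)(t_1^m-t_2^m)/(t_1-t_2)$.
\item[(Y2)] For $s\in k$ there is a Hopf algebra automorphism $\tau_s$ of $Y$ which fixes $\fg$ and sends $J(x)$ to $J(x)+sx$.
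\end{enumerate}

Fix $\kappa\in k^\times$. We put $\YY=\YY(\fg)=Y\ot k[e]$, with $\fg\oplus ke$ primitive and
\begin{equation}
\label{eq:twisted}
\Delta(J(x))=J(x)\ot1+1\ot J(x)+\tfrac12\bigl(\delta(x)-\kappa\,x\wedge e\bigr).
\end{equation}
This defines an algebra map: it is obtained from $(\tau_{s_1}\ot\tau_{s_2})\circ\Delta_Y$ by substituting the central elements $s_1=-\frac\kappa2(1\ot e)$ and $s_2=\frac\kappa2(e\ot1)$. Coassociativity is clear on the generators. Changing $\kappa$ amounts to rescaling $e$, and $\YY/(e)=Y$. The same formulas define a Hopf algebra $\widetilde\YY=\widetilde Y\ot k[e]$. We give $e$ the $J$-degree $0$.

\begin{lemma}
\label{lem:yangian}
\begin{enumerate}
\item $\YY$ and $Y$ are connected, with primitive elements $\fg\oplus ke$ and $\fg$ respectively.
\item The kernels of $\widetilde\YY\to\YY$ and $\widetilde Y\to Y$ are generated by a $\fg$-submodule $\widetilde N\subset\widetilde Y$ isomorphic to $N$. Its elements are primitive for both coproducts.
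\end{enumerate}
\end{lemma}

\begin{proof}
(1) Giving $x$ and $e$ degree $1$ and $J(x)$ degree $2$ defines a coalgebra filtration which starts with $k$. So both Hopf algebras are connected. The leading term of a primitive element of $J$-degree $m\ge1$ is primitive in $U(\fg[t]\oplus ke)$, so it is $xt^m$ with $x\ne0$. Reducing modulo $e$, we find that $xt^m$ has zero cobracket. This contradicts (Y1).

(2) The associated graded of $\widetilde Y$ is the enveloping algebra of the semidirect product of $\fg$ with the free Lie algebra on $J(\fg)$. Its map to $U(\fg[t])$ is bijective in degrees $\le1$. By Proposition \ref{prop:gl}(2) the kernel is generated by a copy of $N$ in degree $2$. Lift this copy equivariantly to a subspace $\widetilde N$ of $\ker(\widetilde Y\to Y)$. Then $\widetilde N$ generates both kernels.

For $r\in\widetilde N$ the element $\Delta(r)-r\ot1-1\ot r$ of $\widetilde\YY\ot\widetilde\YY$ has total $J$-degree at most $1$, because the leading term of $r$ is primitive. Its image in $\YY\ot\YY$ vanishes, so it is zero. Now put $e=0$ to treat $\widetilde Y$.
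\end{proof}

\section{Universal connected Hopf algebras}
\label{sec:universal}

In this section $\Oscr$ denotes either the structure sheaf of a smooth projective variety $X$, or a finitely generated graded commutative domain $A=k\oplus A_1\oplus\cdots$. In the first case $\End(\Oscr)$ consists of the endomorphisms of $\Oscr_X$ as a sheaf of vector spaces. In the second it consists of the linear maps of degree zero. The derivations in $\End(\Oscr)$ form a finite dimensional Lie algebra $\Der(\Oscr)$.

\subsection{The construction}

We say that a connected coalgebra $C$ \emph{measures} $\Oscr$ if it is equipped with a linear map $C\to\End(\Oscr)$ such that the grouplike element acts as the identity and
\[
c(fg)=c_{(1)}(f)\,c_{(2)}(g),\qquad c(1)=\epsilon(c).
\]
An \emph{action} of a Hopf algebra on $\Oscr$ is an algebra map to $\End(\Oscr)$ satisfying the same identities. It is \emph{inner faithful} if its kernel contains no non-zero Hopf ideal. The following is the connected part of Sweedler's universal measuring bialgebra \cite[Ch.~VII]{sweedler}.

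\begin{proposition}
\label{prop:universal}
There is a terminal connected coalgebra $\Uscr=\Uscr(\Oscr)$ measuring $\Oscr$. It is a Hopf algebra acting on $\Oscr$, with primitive elements $\Der(\Oscr)$. Every action of a connected Hopf algebra $H$ comes from a unique Hopf algebra map $H\to\Uscr$.
\end{proposition}

\begin{proof}
In the cofree coalgebra on $\End(\Oscr)$, take the sum of all connected subcoalgebras which measure. They contain the same grouplike element, so the sum is connected, and it is clearly terminal. The coalgebra $\Uscr\ot\Uscr$ measures by composition, and this defines the product. The bialgebra axioms, and the multiplicativity of $H\to\Uscr$, follow from uniqueness. To find the primitive elements, apply the universal property to the two-dimensional connected coalgebra.
\end{proof}

We write $\Uscr(X)$ for $\Uscr(\Oscr_X)$.

\subsection{An upper bound}

Let $K=K_\Oscr\subset\Lambda^2\Der(\Oscr)$ be the space of skew tensors which vanish as bivector fields:
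\[
K=\Bigl\{\textstyle\sum_i x_i\ot y_i\in\Lambda^2\Der(\Oscr)\ \Big|\ \sum_i x_i(f)y_i(g)=0\text{ for all }f,g\Bigr\}.
\]
We write $K_X$ and $K_A$ in the two cases.

\begin{proposition}
\label{prop:bound}
One has $\gr\Uscr\subset C(K)$. Moreover $\Uscr$ is cocommutative if and only if $K=0$, and then $\Uscr=U(\Der(\Oscr))$.
\end{proposition}

\begin{proof}
Let $c\in\Uscr_2$ with $\epsilon(c)=0$ have reduced coproduct $\sum_i x_i\ot y_i$. The expression
\[
\textstyle\sum_i x_i(f)y_i(g)=c(fg)-c(f)g-fc(g)
\]
is symmetric in $f$ and $g$. Hence $\gr_2\Uscr\subset S^2\Der(\Oscr)+K$. Since $\gr\Uscr$ is a graded subcoalgebra of the tensor coalgebra, it lies in $C(K)$.

If $K=0$, then $C(K)$ consists of the symmetric tensors, so the embedding $U(\Der(\Oscr))\to\Uscr$ is onto. Now let $0\ne w\in K$. Adjoin to the coalgebra $k\oplus\Der(\Oscr)$ an element with reduced coproduct $w$, and let it act by zero. The resulting coalgebra measures $\Oscr$, embeds in $\Uscr$, and is not cocommutative.
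\end{proof}

\subsection{Comparison with Manin's Hopf algebra}

We let $\uend(A)$ and $\uaut(A)$ coact on the right. Passing to the left coactions of \cite{rvdb1} reverses the coproduct.

\begin{proposition}
\label{prop:manin}
One has $\Uscr(A)=\Dist(\uaut(A))$.
\end{proposition}

\begin{proof}
The algebra $\uaut(A)$ is generated by the matrix coefficients of $A$ and their images under the powers of the antipode $S$. An element $d\in(I/I^2)^*$ satisfies $d\circ S=-d$, so it is determined by its action on $A$. Hence $I/I^2$ is finite dimensional, and the connected Hopf algebra $\Dist(\uaut(A))$ maps injectively to $\Uscr(A)$.

Conversely, $A$ is a comodule algebra over the finite dual $\Uscr(A)^\circ$. The resulting map $\uaut(A)\to\Uscr(A)^\circ$ is a Hopf pairing, under which $\Uscr(A)_n$ annihilates $I^{n+1}$. So we get a map $\Uscr(A)\to\Dist(\uaut(A))$ compatible with the actions on $A$. Its composition with the previous map is the identity of $\Uscr(A)$, by the universal property.
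\end{proof}

\begin{proposition}
\label{prop:poly}
If $A=S(V)$ is a polynomial ring, then $\gr\Uscr(A)=C(K_A)$, and $U(\fm(K_A))\cong\uend(A)$ as algebras.
\end{proposition}

\begin{proof}
Here $\Der(A)=\fgl(V)$. Let $(E_{ij})$ be its standard basis and $(\xi_{ij})$ the dual basis. For $f\in V$ put $\xi(f)=\sum E_{ij}(f)\ot\xi_{ij}$. By the definition of $K_A$, the coefficients of the commutators $[\xi(f),\xi(g)]$, with $f,g\in V$, span $K_A^\perp$. These coefficients are also the defining relations of $\uend(A)$.

It follows that $f\mapsto f\ot1+\xi(f)$ extends to an algebra map $A\to A\ot U(\fm(K_A))$. Thus $C(K_A)$ measures $A$, and the map $C(K_A)\to\Uscr(A)$ is the identity on primitive elements. This gives the inclusion opposite to that of Proposition \ref{prop:bound}.
\end{proof}

\section{Hermitian symmetric spaces}
\label{sec:hermitian}

Let $X=G/P$ be a Hermitian symmetric space with coordinate ring $A$, where $G$ is simply connected. The parabolic $\fp$ is maximal, and its simple root $\alpha_P$ occurs in $\theta$ with coefficient one. Let $\fu$ be the nilradical of $\fp$ and let $h$ be the fundamental coweight dual to $\alpha_P$. Then $\operatorname{ad}h$ is the identity on $\fu$, and
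\[
\fp^\perp=\fu,\qquad[\fp,\fp]^\perp=\fu\oplus kh .
\]
We recall some classical facts. The ring $A$ is generated by the simple $G$-module $A_1$, with quadratic relations (Kostant), and it is factorial \cite{vp}. The punctured cone $\hat X=\operatorname{Spec}A\setminus\{0\}$ is $G/[P,P]$. One has $H^0(X,T_X)=\fg$ \cite{demazure}, and hence $\Der(A)=\fg\oplus ke$, where $e$ is the Euler derivation.

\subsection{Bivector fields}

\begin{lemma}
\label{lem:K}
\begin{enumerate}
\item There are $\kappa,\kappa'\in k^\times$ such that, as tensor fields on $\hat X$, one has $\delta(x)=\kappa\,x\wedge e$ for all $x\in\fg$, and $\Omega=\kappa'\,e\ot e$.
\item $K_X=\delta(\fg)\oplus N_X$. Here $N_X$ is one of the two summands of $N$ if $X=\PP^n$ with $n\ge2$, and $N_X=0$ otherwise.
\item $K_A=\{\delta(x)-\kappa\,x\wedge e\mid x\in\fg\}\oplus N_X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By equivariance it suffices to work at the base point, where the cotangent space is $\fu\oplus kh$. The Euler field there is a non-zero multiple of the linear form $\zeta$ with $\zeta(\fu)=0$ and $\zeta(h)=1$. For $u,v\in\fu\oplus kh$ we have
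\[
[v,u]=\zeta(v)u-\zeta(u)v,\qquad(u,v)=(h,h)\zeta(u)\zeta(v).
\]
Now use \eqref{eq:delta}.

(2) The cotangent space of $X$ at the base point is $\fu$. So $K_X$ is the orthogonal of the submodule $M$ generated by $\Lambda^2\fu$. As $\fu$ is abelian, $M\subset N$. If $\alpha\ne\alpha_P$, the highest weight vector $e_\theta\wedge e_{\theta-\alpha}$ lies in $\Lambda^2\fu$. Inspection of the extended Dynkin diagrams shows that $(\theta,\alpha_P)\ne0$ only for the end nodes in type $A$. Thus $M=N$ unless $X$ is a projective space. For $\PP^n$ with $n\ge2$, the space $\Lambda^2\fu$ is simple over the Levi subgroup, so $M$ is exactly one of the two summands. For $\PP^1$ we have $N=0$.

(3) The bivector fields of degree zero on $\hat X$ which project to zero on $X$ form a copy $\fg\wedge e$ of $H^0(X,T_X)=\fg$. Hence putting $e=0$ embeds $K_A$ in $K_X$. Moreover $N_X$ maps equivariantly to this copy of $\fg$, and this map is zero by Proposition \ref{prop:gl}(1). Together with (1) this proves the claim.
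\end{proof}

From now on $\YY$ is defined using this value of $\kappa$. Let $\eta$ be the linear form on $\fg\oplus ke$ with $\eta(\fg)=0$ and $\eta(e)=1$. By Lemma \ref{lem:K}, the relations $K_A^\perp$ are spanned by $K_X^\perp\subset\Lambda^2\fg^*$ and by the elements
\begin{equation}
\label{eq:D}
[\eta,\xi]-D(\xi),\qquad\xi\in\fg^*,
\end{equation}
where $D:\fg^*\to\Lambda^2\fg^*$ is a suitable multiple of the transpose of the bracket.

\begin{lemma}
\label{lem:semidirect}
One has $\fm(K_A)=\fm(K_X)\rtimes k\eta$.
\end{lemma}

\begin{proof}
We must show that $D$, extended to a derivation of $T(\fg^*)$, preserves the ideal generated by $K_X^\perp$. Put $W=S^2\fg+K_X$ and let $\sum x\ot y\ot z$ belong to $(W\ot\fg)\cap(\fg\ot W)$. By duality we have to check that
\begin{equation}
\label{eq:want}
\textstyle\sum\bigl([x,y]\ot z+x\ot[y,z]\bigr)\in W.
\end{equation}
The space $W$ is $\fg$-stable. Letting the first factor act on the last two, and the last factor on the first two, we find that $W$ contains
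\[
\textstyle\sum\bigl([x,y]\ot z+y\ot[x,z]\bigr)\quad\text{and}\quad\sum\bigl([z,x]\ot y+x\ot[z,y]\bigr).
\]
Their difference is the tensor in \eqref{eq:want} plus a symmetric tensor.
\end{proof}

\begin{example}
For $X=\PP^1$ we have $K_X=\Lambda^2\fg$, so $\fm(K_X)$ is free on three generators. By Proposition \ref{prop:poly}, the Hilbert series of $\gr\Dist(\Oscr_{\tt nc}(\GL_2))$ is $1/((1-t)(1-3t))=1/(1-4t+3t^2)$. This reflects the four entries and three relations of the Manin matrix in \cite{rvdb1}.
\end{example}

\subsection{The Yangian is universal}

\begin{theorem}
\label{th:yangian}
Assume $X\ne\PP^1$. Letting $\fg$ and $e$ act in the usual way, and $J(x)$ by zero, defines actions of $\YY$ on $A$ and of $Y$ on $\Oscr_X$. The resulting maps
\[
\YY\to\Uscr(A),\qquad Y\to\Uscr(X)
\]
are injective. If $X$ is not a projective space they are isomorphisms, and $\gr\Uscr(A)=C(K_A)$.
\end{theorem}

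\begin{proof}
The prescription makes $A$ into a $\widetilde\YY$-module. By \eqref{eq:twisted} and Lemma \ref{lem:K}(1), the module algebra identities hold for the generators, and hence for all elements. By Lemma \ref{lem:yangian}(2), the elements of $\widetilde N$ then act by derivations. This gives a $\fg$-linear map $\widetilde N\to\fg\oplus ke$, which is zero by Proposition \ref{prop:gl}(1). So $\YY$ acts on $A$. The map $\YY\to\Uscr(A)$ is injective on primitive elements by Lemma \ref{lem:yangian}(1), so it is injective.

Assume that $X$ is not a projective space. By Lemma \ref{lem:K}(2), Proposition \ref{prop:gl}(2) and Lemma \ref{lem:semidirect},
\begin{equation}
\label{eq:mKA}
\fm(K_X)=t\fg[t],\qquad\fm(K_A)=t\fg[t]\rtimes k\eta .
\end{equation}
Consider the coradical filtration $(\YY_n)_n$. Its associated graded algebra is commutative, so $[\YY_a,\YY_b]\subset\YY_{a+b-1}$. Also $J(\fg)\subset\YY_2$. For $m\ge1$, every element of $\fg t^m$ is a sum of iterated brackets of $m$ elements of $\fg t$. It is therefore the leading term, for the $J$-degree, of an element of $\YY_{m+1}$.

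Choose such lifts for a homogeneous basis of $\fg[t]$. Give the lifts of $\fg t^m$ weight $m+1$, for $m\ge0$, and give $e$ weight $1$. By (Y1) the ordered monomials in these elements are linearly independent. Those of weight at most $n$ lie in $\YY_n$. By \eqref{eq:mKA} and the Poincar\'e--Birkhoff--Witt theorem, their number is $\dim C(K_A)_{\le n}$. With Proposition \ref{prop:bound} we obtain
\[
\dim C(K_A)_{\le n}\le\dim\YY_n\le\dim\Uscr(A)_n\le\dim C(K_A)_{\le n}.
\]
So equality holds throughout, which proves the statements about $A$.

The proof for $X$ is the same with $e$ and $\eta$ omitted, since $\delta(x)$ vanishes as a bivector field on $X$.
\end{proof}

\begin{corollary}
\label{cor:all}
For every Hermitian symmetric space, $\gr\Uscr(A)=C(K_A)$. The algebras $\Uscr(A)$ and $U(\fg\oplus ke)$ have the same image in $\End(A)$.
\end{corollary}

\begin{proof}
By Theorem \ref{th:yangian} only the case $A=S(V)$ remains, and then the first claim is Proposition \ref{prop:poly}. By induction on $n$, the elements of $\Uscr(A)_n$ act as differential operators of order at most $n$. The algebra of differential operators of degree zero on $S(V)$ is generated by $\fgl(V)$.
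\end{proof}

\subsection{Pointed Hopf algebras}

The group $\Aut(A)$ of graded automorphisms acts on $\Uscr(A)$ by functoriality, and the smash product acts on $A$.

\begin{theorem}
\label{th:pointed}
Assume that $X$ is neither a projective space nor a quadric. A pointed Hopf algebra $H$ acting inner faithfully on $A$ is a Hopf subalgebra of $\YY\rtimes k\Aut(A)$.
\end{theorem}

\begin{proof}
We first show that $\gamma-1$ has rank at least two on $A_1$ for every $1\ne\gamma\in\Aut(A)$. Suppose that its image is a line $kv$. Let $Q\subset S^2A_1$ be the space of quadratic relations. For $q\in Q$, the element $\gamma q-q$ of $Q$ is divisible by $v$. It is therefore zero, as $A$ is a domain. So $\gamma$ lies in the kernel of $\Aut(A)\to\GL(Q)$.

By our assumption $\dim Q\ge2$. As $A_1$ is simple, $G$ acts non-trivially on $Q$. The Lie algebra of the kernel is thus an ideal of $\fg\oplus ke$ containing neither $\fg$ nor $e$, so it is zero. Hence the kernel is finite and normal, so it commutes with $G$ and consists of scalars. This is a contradiction.

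By inner faithfulness, the group $\Gamma$ of grouplike elements of $H$ embeds in $\Aut(A)$. Let $u\in H$ satisfy $\Delta(u)=u\ot1+\gamma\ot u$ with $1\neq\gamma\in\Gamma$. Commutativity of $A$ gives
\[
u(f)(\gamma g-g)=u(g)(\gamma f-f)\qquad(f,g\in A).
\]
Choose $f,g\in A_1$ with $\gamma f-f$ and $\gamma g-g$ linearly independent. These are non-associate primes of the factorial ring $A$, so $u(f)=a(\gamma f-f)$ for some $a\in k$. The displayed identity, with $g$ now arbitrary, shows that $u-a(\gamma-1)$ acts by zero. This skew-primitive element generates a Hopf ideal, so it vanishes.

Thus no two distinct grouplike elements are linked by a non-trivial skew-primitive element. A pointed coalgebra is the direct sum of its link-indecomposable components \cite{montgomery}. Hence $H=H^1\rtimes k\Gamma$, where $H^1$ is the largest connected subcoalgebra containing $1$. By Proposition \ref{prop:universal}, the map $H^1\to\Uscr(A)=\YY$ is $\Gamma$-equivariant. It is injective, since a primitive element acting by zero generates a Hopf ideal.
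\end{proof}

\section{Varieties with reductive automorphism group}

In this section $X$ is a smooth projective variety for which $G=\Aut^0(X)$ is a reductive linear algebraic group. We put $\fg=H^0(X,T_X)$, with center $\fz$, and $K=K_X$.

\subsection{Hermitian factors}

\begin{definition}
A simple ideal $\fs\subset\fg$ is \emph{Hermitian} if its isotropy algebra at a general point of $X$ is conjugate to $\fp$ or to $[\fp,\fp]$, where $\fp\subsetneq\fs$ is parabolic with abelian nilradical.
\end{definition}

Let $\fg_1,\ldots,\fg_r$ be the Hermitian ideals, and let $\fg'$ be the sum of $\fz$ and the remaining simple ideals. We write $G_i$, $X_i$, $\hat X_i$, $A_i$, $e_i$ for the data of \S\ref{sec:hermitian} attached to $\fg_i$. A general $G_i$-orbit is $X_i$ in the first case of the definition. In the second case it is the quotient of $\hat X_i$ by a finite group of scalars.

\begin{lemma}
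\label{lem:z}
There is an element $z_i\in\fz$ such that the equivariant maps $\hat X_i\to X$ onto the general $G_i$-orbits carry $e_i$ to $z_i$.
\end{lemma}

\begin{proof}
In the first case take $z_i=0$. In the second case, the Euler fields of the orbits give a tangent vector $z_i$ at each point of a dense open set. By Lemma \ref{lem:K}(1),
\[
\delta(x)=\kappa\,x\wedge z_i\quad(x\in\fg_i),\qquad\Omega=\kappa'\,z_i\ot z_i,
\]
where $\delta$ and $\Omega$ refer to $\fg_i$. As the orbits have dimension at least two, the first equations form a linear system with unique solution $z_i$. So $z_i$ is a $G$-invariant rational vector field. The second equation shows that it has no pole along any divisor. Hence $z_i\in\fg^G=\fz$.
\end{proof}

Let $\pi_i:\fg_i\oplus ke_i\to\fg$ be the identity on $\fg_i$ and send $e_i$ to $z_i$.

\begin{lemma}
\label{lem:acts}
The action of $\fg_i\oplus ke_i$ on $\Oscr_X$ through $\pi_i$ extends to an action of $\Uscr(A_i)$. Moreover $\pi_i(K_{A_i})\subset K$.
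\end{lemma}

\begin{proof}
Put $U=U(\fg_i\oplus ke_i)$. The maps in Lemma \ref{lem:z} intertwine the actions of $U$, and their images cover a dense open subset of $X$. Hence an element of $U$ which acts by zero on $A_i$ acts by zero on $\Oscr_X$. The same holds for elements of $U\ot U$, viewed as bidifferential operators. This gives the second claim.

For the first, let $y\in\Uscr(A_i)$ act on $\Oscr_X$ as any element of $U$ having the same effect on $A_i$. Such an element exists by Corollary \ref{cor:all}. By the above this is well defined, and the module algebra identities pass from $A_i$ to $\Oscr_X$.
\end{proof}

\subsection{The vanishing bivector fields}

\begin{lemma}
\label{lem:solvable}
Let $\fs\subset\fg$ be a simple ideal, and let $\fh\subsetneq\fs$ be its isotropy algebra at some point. If $\fh^\perp$ generates a solvable subalgebra of $\fs$, then $[\fp,\fp]\subset\fh\subset\fp$ for some parabolic $\fp\subsetneq\fs$.
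\end{lemma}

\begin{proof}
The space $\fh^\perp$ lies in a Borel subalgebra $\fb$, so $\fh\supset\fb^\perp=[\fb,\fb]$. Now use that a closed subgroup containing a maximal unipotent subgroup lies between a parabolic subgroup and its commutator subgroup \cite[\S7]{timashev}.
\end{proof}

\begin{proposition}
\label{prop:Kgeneral}
One has $K=\sum_i\pi_i(K_{A_i})$.
\end{proposition}

\begin{proof}
The $G$-module $\Lambda^2\fg$ is the direct sum of the submodules
\[
\Lambda^2\fz,\qquad\fs\wedge\fs',\qquad\delta(\fs)\oplus(\fs\wedge\fz),\qquad N(\fs),
\]
where $\fs$ and $\fs'\neq\fs$ run through the simple ideals. No two of these have a common simple constituent. So it suffices to intersect $K$ with each of them. Given $\fs$, let $\fh\subsetneq\fs$ be its isotropy algebra at a general point. Then $\fa=\fh^\perp\subset\fs$ is the cotangent space of the orbit.

\emph{Step 1.} The central torus of $G$ acts faithfully, and hence generically freely. So $K\cap\Lambda^2\fz=0$.

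\emph{Step 2.} Let $v\ne0$ be a vector field commuting with $\fs$. We claim that $\fs\wedge v\not\subset K$. Otherwise each $x\in\fs$ is of the form $f_xv$, for a rational function $f_x$ with $v(f_x)=0$. But then $\fs$ is abelian. It follows that $K$ meets neither $\fs\wedge\fs'$ nor $\fs\wedge\fz$.

\emph{Step 3.} Suppose that $K$ meets $\delta(\fs)\oplus(\fs\wedge\fz)$. By Step 2 the intersection is the simple module $\{\delta(x)-x\wedge z\mid x\in\fs\}$, for some $z\in\fz$. As $\delta(x)$ is tangent to the $\fs$-orbits, so is $z$ at a general point. Thus $z$ defines a linear form $\zeta$ on $\fa$, and \eqref{eq:delta} gives
\[
[v,u]=\zeta(v)u-\zeta(u)v\qquad(u,v\in\fa).
\]
So $\fa$ is a solvable subalgebra, and every plane in $\fa$ is a subalgebra. Let $\fp$ be as in Lemma \ref{lem:solvable}. Its nilradical $\fu=\fp^\perp$ lies in $\fa$. Nilpotent Lie algebras of dimension two are abelian, so $\fu$ is abelian. Then $\fp$ is maximal, and $[\fp,\fp]$ has codimension one in it. Hence $\fs=\fg_i$ for some $i$. By Lemmas \ref{lem:K}(3) and \ref{lem:acts}, our simple intersection meets $\pi_i(K_{A_i})$, so it is contained in it.

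\emph{Step 4.} Suppose that $K$ contains a simple summand $N'$ of $N(\fs)$. Then $\Lambda^2\fa\perp N'$. Since $\fs\ne\fsl_2$, it cannot act non-trivially on a curve, so $\dim\fa\ge2$.

Assume first that $\fs$ is not of type $A$, so that $N'=N(\fs)$. The planes $W\subset\fs$ with $\Lambda^2W\perp N(\fs)$ form a non-empty closed invariant subset of a Grassmannian. By Borel's fixed point theorem, one of them is stable under a Borel subgroup. Such a plane is spanned by $e_\theta$ and $e_{\theta-\alpha}$, for a simple root $\alpha$. By Proposition \ref{prop:gl}(1), this contradicts $N(\fs)\cap N(\fs)^\perp=0$.

So $\fs=\fsl(V)$ with $\dim V\ge3$. As $N'$ is not self-dual, its orthogonal in $\Lambda^2\fs$ is $\delta(\fs)\oplus N'$. By Lemma \ref{lem:K}(2) this is $K_Z$, where $Z$ is one of $\PP(V)$ and $\PP(V^*)$; the two cases are exchanged by the outer automorphism. Hence the elements of $\fa$, viewed as vector fields on $Z$, are rational multiples of a single one. The same is then true for the Lie algebra they generate.

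We claim that this Lie algebra is solvable. If not, it contains a copy of $\fsl_2$ whose orbits on $Z$ have dimension at most one. Every point of $Z$ is then fixed by some Borel subgroup of $\SL_2$. So the fixed locus of a given Borel subgroup has codimension at most one, and $V$ has a weight space of codimension at most one. This is impossible, since $\dim V\ge3$ and the weights are symmetric and not all zero.

Let $\fp$ be as in Lemma \ref{lem:solvable}, with nilradical $\fu\subset\fa$. Since $\Lambda^2\fu\perp N'$, the space $\Lambda^2\fu$ cannot contain both highest weight vectors of $N(\fs)$. So $\theta-\alpha$ is not a root of $\fu$ for one of the end nodes $\alpha$. This forces $\fp$ to be the maximal parabolic of $\alpha$. Hence $\fs=\fg_i$ with $X_i$ a projective space, and $N'\subset K_{X_i}$. By Lemma \ref{lem:K} we get $N'=N_{X_i}\subset K_{A_i}$.
\end{proof}

\subsection{The structure theorem}

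\begin{theorem}
\label{th:reductive}
Put $H=\Uscr(A_1)\ot\cdots\ot\Uscr(A_r)\ot U(\fg')$. There is a surjective Hopf algebra map $H\to\Uscr(X)$ whose kernel is generated by the elements $e_i-z_i$. Moreover $\gr\Uscr(X)=C(K)$, and $\Uscr(X)$ is cocommutative if and only if $r=0$.
\end{theorem}

\begin{proof}
The actions in Lemma \ref{lem:acts} are through the algebras $U(\fg_i+kz_i)$. So they commute with each other and with $\fg'$, and $H$ acts on $\Oscr_X$. The resulting map $H\to\Uscr(X)$ kills the primitive elements $e_i-z_i$. By Corollary \ref{cor:all} and Proposition \ref{prop:bound}, it induces a map $\gr H\to C(K)$. This is dual to the map of enveloping algebras induced by a map of graded Lie algebras
\[
\phi:\fm(K)\to\fm(K_{A_1})\times\cdots\times\fm(K_{A_r})\times\fg'^*,
\]
where $\fg'^*$ is abelian. In degree one, $\phi$ is the transpose of the surjection $\bigoplus_i(\fg_i\oplus ke_i)\oplus\fg'\to\fg$. So there it is injective, with cokernel of dimension $r$.

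We claim that $\phi$ is bijective in degrees $\ge2$. By Proposition \ref{prop:Kgeneral} and \eqref{eq:D}, the relations of $\fm(K)$ include $K_{X_i}^\perp\subset\Lambda^2\fg_i^*$, as well as
\[
[\fg_i^*,\fg_j^*]=0\ \ (i\ne j),\qquad[\fg'^*,\fg'^*]=0,\qquad[\zeta,\xi]=\zeta(z_i)D(\xi)\ \ (\zeta\in\fg'^*,\ \xi\in\fg_i^*).
\]
Thus there is a map $\prod_i\fm(K_{X_i})\to\fm(K)$, and it is onto in degrees $\ge2$. By Lemma \ref{lem:semidirect}, its composition with $\phi$ is bijective in those degrees. This proves the claim.

It follows that $\gr H\to C(K)$ is surjective, and that the Hilbert series of $C(K)$ is $(1-t)^r$ times that of $\gr H$. Now $\gr H$ is a polynomial ring, and the $e_i-z_i$ are $r$ independent elements of degree one in the kernel. Comparing Hilbert series, we see that they generate the kernel. The assertions about $H$ follow by induction on the coradical filtration. The last assertion follows from Propositions \ref{prop:bound} and \ref{prop:Kgeneral}.
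\end{proof}

\begin{example}
Let $X$ be a flag variety for which $G=\Aut^0(X)$ is simple. Then
\[
\Uscr(X)=
\begin{cases}
\Dist(\Oscr_{\tt nc}(\GL_{n+1}))/(e)&\text{if $X=\PP^n$,}\\
Y(\fg)&\text{if $X$ is any other Hermitian symmetric space,}\\
U(\fg)&\text{otherwise.}
\end{cases}
\]
\end{example}

\section{Exceptional objects}

In this section $\fg\ne\fsl_2$ is simple and $Y=Y(\fg)$. Unless stated otherwise, comodules are finite dimensional right $Y$-comodules.

\subsection{A Whitehead lemma for the Yangian}

\begin{proposition}
\label{prop:whitehead}
Let $\omega$ be an exact $k$-linear monoidal functor from comodules to finite dimensional vector spaces. There is a unique monoidal isomorphism from the forgetful functor to $\omega$.
\end{proposition}

\begin{proof}
The monoidal automorphisms of the forgetful functor are the characters of $Y$. The only character is $\epsilon$, since $\fg$ and $J(\fg)$ are spanned by commutators. This gives uniqueness.

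By \cite{ulbrich}, $\omega$ is the cotensor product with a left $Y$-comodule algebra $B$. Denote its coaction by $\lambda$. As $\omega$ is exact and $\omega(k)=k$, the comodule $B$ is injective with socle $k$. Since $Y$ is connected, there is an isomorphism of left comodules $j:Y\to B$ with $j(1)=1$. It suffices to find a map of comodule algebras $\gamma:Y\to B$. Indeed such a map is bijective on socles, and both comodules are injective, so it is an isomorphism.

The elements $b\in B$ with $\lambda(b)-1\ot b\in\fg\ot1$ form a Lie algebra $k\oplus j(\fg)$, which is a central extension of $\fg$. It splits. So there is a Lie algebra map $\gamma:\fg\to B$ with $\lambda(\gamma(x))=x\ot1+1\ot\gamma(x)$.

Next let $W$ be the space of those $b\in B$ for which
\[
\lambda(b)=J(x)\ot1+1\ot b+\tfrac12(\id\ot\gamma)(\delta(x))
\]
holds for some $x\in\fg$. The map $b\mapsto x$ has kernel $k$. It is surjective: if $j(x_a)=\gamma(x_a)+c_a$ with $c_a\in k$, then $j(J(x))-\frac12\sum_ac_a\gamma([x,x_a])$ maps to $x$. The space $W$ is stable under commutators with $\gamma(\fg)$, and $W\to\fg$ is $\fg$-linear. Choose a $\fg$-linear section, and denote it by $x\mapsto\gamma(J(x))$.

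We have now defined an algebra map $\gamma:\widetilde Y\to B$ compatible with the coactions of $Y$. The elements of $\widetilde N$ are primitive and vanish in $Y$. So their images are coinvariant, that is, they are scalars. As $\Hom_\fg(N,k)=0$ these scalars are zero, and $\gamma$ factors through $Y$.
\end{proof}

\subsection{The action on Ext-groups}

Let $X$ be any smooth projective variety with an action of $Y$ on $\Oscr_X$. By Theorem \ref{th:yangian}, this includes all Hermitian symmetric spaces of dimension at least two.

For a coherent sheaf $F$ and a comodule $M$, let $F\tl M$ be the sheaf $F\ot M$ with the $\Oscr_X$-module structure
\[
f\cdot(s\ot m)=m_{(1)}(f)\,s\ot m_{(0)}.
\]
We keep the notation $F\ot M$ for the untwisted structure. The operation $\tl$ is exact in both variables, and
\[
F\tl k=F,\qquad(F\tl M)\tl M'=F\tl(M\ot M').
\]
Since $Y$ is connected, $F\tl M$ is an iterated extension of copies of $F$. In particular it is coherent. We apply $\tl$ termwise to $D^b(X)$.

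Recall that $E\in D^b(X)$ is \emph{exceptional} if $\Hom(E,E)=k$ and $\Ext^i(E,E)=0$ for $i\ne0$.

\begin{theorem}
\label{th:ext}
Let $E,F,F'\in D^b(X)$ be exceptional.
\begin{enumerate}
\item Each $\Ext^i(E,F)$ is canonically a $Y$-module, and the composition maps
\[
\Ext^i(E,F)\ot\Ext^j(F,F')\to\Ext^{i+j}(E,F')
\]
are $Y$-linear.
\item If $E$ is a sheaf, then $Y$ acts on it, with $y(fs)=y_{(1)}(f)\,y_{(2)}(s)$.
\item If $E$ and $F$ are complexes of $\fg$-equivariant sheaves, the action in \textup{(1)} extends the usual action of $\fg$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\omega(M)=\Hom(E,E\tl M)$. Short exact sequences of comodules give distinguished triangles, and $\Ext^1(E,E)=0$. So $E\tl M$ is a direct sum of $\dim M$ copies of $E$. It follows that $\omega$ is exact, and that the evaluation map $E\ot\omega(M)\to E\tl M$ is an isomorphism. Applying this twice shows that the maps
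\[
\omega(M)\ot\omega(M')\to\omega(M\ot M'),\qquad a\ot a'\mapsto(a\tl M')\circ a',
\]
are bijective. They are visibly associative and unital, so $\omega$ is monoidal.

Proposition \ref{prop:whitehead} now yields a unique family of isomorphisms
\[
u^E_M:E\ot M\to E\tl M
\]
which is natural in $M$ and satisfies $u^E_k=\id$ and
\begin{equation}
\label{eq:cocycle}
u^E_{M\ot M'}=(u^E_M\tl M')\circ(u^E_{M'}\ot\id_M).
\end{equation}
Here we identify $(E\tl M')\ot M$ with $(E\ot M)\tl M'$.

(1) For $\varphi\in\Ext^i(E,F)$ consider
\[
\rho_M(\varphi)=(u^F_M)^{-1}\circ(\varphi\tl M)\circ u^E_M\ \in\ \Ext^i(E,F)\ot\End(M).
\]
This is natural in $M$. So there is a unique linear map $Y\to\Ext^i(E,F)$, written $y\mapsto\varphi\cdot y$, such that $\rho_M(\varphi)$ sends $m$ to $(\varphi\cdot m_{(1)})\ot m_{(0)}$ for all $M$.

We have $\varphi\cdot1=\varphi$. By \eqref{eq:cocycle}, $\rho_{M\ot M'}(\varphi)$ is obtained by applying $\rho_{M'}$ to the coefficients of $\rho_M(\varphi)$. Hence $\varphi\cdot(yy')=(\varphi\cdot y)\cdot y'$. From $\rho_M(\psi\varphi)=\rho_M(\psi)\rho_M(\varphi)$ we get
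\[
(\psi\varphi)\cdot y=(\psi\cdot y_{(1)})(\varphi\cdot y_{(2)}).
\]
Therefore $y\varphi:=\varphi\cdot S^{-1}(y)$ is a left action with $y(\psi\varphi)=(y_{(2)}\psi)(y_{(1)}\varphi)$, as required.

(2) If $E$ is a sheaf, naturality gives operators $s\mapsto y(s)$ such that
\begin{equation}
\label{eq:sheaf}
u^E_M(s\ot m)=m_{(1)}(s)\ot m_{(0)}.
\end{equation}
They form an action by \eqref{eq:cocycle}. The stated rule expresses the $\Oscr_X$-linearity of $u^E_M$.

(3) For an equivariant complex, \eqref{eq:sheaf} defines a family satisfying \eqref{eq:cocycle} on the comodules over $U(\fg)\subset Y$. Such a family is unique, since $U(\fg)$ has no character other than $\epsilon$. So it agrees with $u^E$ on these comodules. The action in (1) then becomes $x\varphi=x\circ\varphi-\varphi\circ x$ for $x\in\fg$.
\end{proof}

\begin{example}
The structure sheaf of a Hermitian symmetric space is exceptional. So in dimension at least two, the cohomology groups of every exceptional bundle are Yangian modules. For the line bundles $L^n$ these are Drinfeld's modules.

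Theorem \ref{th:ext} also excludes certain representations. Outside type $A$, the adjoint representation does not extend to the Yangian, although $\fg\oplus k$ does \cite{drinfeld,cp}. In those types $\fg$ is therefore never an $\Ext$-group between two equivariant exceptional objects. This explains the extra summand in the space $\Lambda^2V\oplus k$, the degree two part of the graded Clifford algebra, which occurs in Kapranov's description \cite{kapranov} of the derived category of a quadric in $\PP(V)$.
\end{example}

\end{document}
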